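\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Ka}{K_{\mathrm I}}
\newcommand{\Kb}{K_{\mathrm{II}}}
\newcommand{\Kc}{K_{\mathrm{III}}}

\begin{document}

\title{Motion of Non-Planar Crack Fronts in Three-Dimensional Elastic Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quasistatic growth of a crack surface in a three-dimensional isotropic elastic body. The direction of growth is selected by the principle of local symmetry, $\Kb=0$, and the speed of the front is an increasing function of the energy release rate. Neither the surface nor the front is prescribed, and no regularization is added. Short-time existence and uniqueness are proved for $C^{1,\alpha}$ initial cracks of arbitrary shape, provided that $\Ka>0$, $\Kb=0$, and $|\Kc|/\Ka$ is below an explicit constant on the initial front. For Poisson ratios $\nu\ge1/30$ this constant is the fragmentation threshold predicted by Leblond, Karma, and Lazarus, beyond which the linearized problem is ill posed.
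\end{abstract}

\noindent\textbf{Keywords:} Crack Fronts, Principle of Local Symmetry, Stress Intensity Factors

\noindent\textbf{MSC Classification:} 74R10, 35R35, 74G70

\section{Introduction}

Estimates of the lifetime of a flawed structure depend on predicting the surface along which a crack will run. In three dimensions a crack ends along a curve, the front, which can bend both within the crack surface and out of it. When the load contains enough antiplane shear, the front is observed to break into facets (see \cite{PK}). The laws used to describe smooth growth, in theory and in simulations (see \cite{HS,GMB}), express the motion of the front through the singular part of the elastic field. This field depends on the whole surface created so far, so the resulting free boundary problem is nonlocal and has memory.

This paper is concerned with the solvability of that problem. The body occupies a domain $\Omega\subset\R^3$. At time $t$ it contains a crack $\Gamma_t$ with front $\Lambda_t$, and it is in elastic equilibrium with no traction on the crack faces. At a point $x\in\Lambda_t$ let $\tau$ be the unit tangent to the front, $m$ the outer unit conormal of $\Gamma_t$, and $n=m\times\tau$. The stress $\sigma$ defines the three stress intensity factors by
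\begin{equation}\label{sif}
\lim_{r\to0^+}r^{1/2}\sigma(x+rm)\,n=\Kb\,m+\Kc\,\tau+\Ka\,n\,,
\end{equation}
where the customary factor $\sqrt{2\pi}$ is omitted. Up to a material constant, Irwin's expression for the energy release rate is
\[
G:=\Ka^2+\Kb^2+\frac{\Kc^2}{1-\nu}\,,
\]
where $\nu$ is the Poisson ratio. If $V$ denotes the velocity of the front in the direction $m$, the evolution equations are
\begin{equation}\label{law}
V=\psi(G)\,,\qquad \Kb=0\qquad\text{on }\Lambda_t\,.
\end{equation}
Powers $\psi(G)=cG^q$ give the Paris law of fatigue, while $\psi(G)=c(G-G_c)^+$ gives the viscous form of Griffith's criterion. The second equation is the principle of local symmetry of Gol'dstein and Salganik \cite{GS}.

Our main result, Theorem \ref{main}, states that \eqref{law} has a unique solution for a short time, starting from any $C^{1,\alpha}$ crack on whose front $\psi(G)>0$, $\psi'(G)>0$, $\Kb=0$, and $|\Kc|<\rho_*\Ka$. Here
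\begin{equation}\label{rho}
\frac1{\rho_*^2}:=\max\{\chi_1,\chi_2\}\,,\quad
\chi_1:=\frac{3(2-\nu)-4\sqrt2(1-2\nu)}{(1-\nu)(2-3\nu)}\,,\quad
\chi_2:=\frac{2\sqrt2(1-2\nu)-2-\nu}{(1-\nu)(2-\nu)}\,.
\end{equation}
For $\nu\ge1/30$ we have $\rho_*=\chi_1^{-1/2}$, which is about $0.52$ when $\nu=0.3$. This is the critical ratio found in \cite{LKL} by a linear stability analysis under Griffith's criterion. Above it, the linearization of \eqref{law} has modes whose growth rate is proportional to their frequency (Remark \ref{sharp}). We do not prove nonlinear ill-posedness in that range. Nor do we treat initial kinks, which occur when $\Kb\neq0$ at $t=0$, or the rate-independent law $G=G_c$.

The proof starts from an idea of Dal Maso, Fonseca, and Leoni \cite{DFL}. To obtain the law of motion of the contact points of a strained island, they map the moving corner onto a straight wedge. They then treat the transformed Lam\'e system as a perturbation of the wedge problem, on a length scale tied to the time step and with constants independent of that scale. In their setting the singular exponent exceeds $1/2$, and the elastic field drops out of the law of motion. At a crack front the exponent is exactly $1/2$, and the coefficient of the singularity is the law of motion. We straighten all the fronts at once, work on the scale of the time interval, and show that this coefficient is as regular, in space \emph{and in time}, as the tangent plane of the crack. Since no derivative is lost, \eqref{law} can be solved as a fully nonlinear parabolic system of first order. The other tools are standard: Campanato's iteration, Cauchy estimates in a complex parameter, and the freezing of coefficients.

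Rigorous results on cracks with a free path mostly concern planar elasticity. We refer to \cite{FM,Ch} for evolutions based on global minimization, to \cite{ALL,DLT} for evolutions among curves with an imposed curvature bound, and to \cite{AL,LLN} for stress intensity factors. Closest to \eqref{law} are \cite{FHV}, which derives differential equations for the factors along a given path, and \cite{Ne}, which constructs paths for a nonlocal regularization of the principle of local symmetry.

In three dimensions, first-order perturbation formulas for a half-plane crack are due to Rice \cite{Ri}, Gao and Rice \cite{GR}, and Movchan, Gao, and Willis \cite{MGW}. They extend the planar formula of \cite{CR} and underlie \cite{LKL}. We derive them again in Section \ref{sec:lin}, because we need to know that they give the derivative of the nonlinear map. We know of no earlier existence or uniqueness theorem for \eqref{law} with a non-planar crack surface.

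\section{Preliminaries}

We fix $\mu>0$, $\nu\in(-1,1/2)$, and $\alpha\in(0,1/2)$, and we set
\[
\C\xi:=\mu(\xi+\xi^T)+\frac{2\mu\nu}{1-2\nu}(\operatorname{tr}\xi)I\,.
\]
The domain $\Omega$ is bounded and Lipschitz, and the load $g\colon[0,\infty)\to H^1(\Omega;\R^3)$ is Lipschitz continuous. The initial crack is a compact null set $\Gamma_0\subset\overline\Omega$ with the following properties.
\begin{itemize}
\item[(H1)] The set $\Omega\setminus\Gamma_0$ is connected and has the cone property. The load acts on a nonempty relatively open set $\partial_D\Omega\subset\partial\Omega\setminus\Gamma_0$.
\item[(H2)] There is a simple closed curve $\Lambda_0\subset\Omega$, in a neighborhood of which $\Gamma_0$ is a $C^{1,\alpha}$ surface with boundary $\Lambda_0$.
\end{itemize}
By (H1), Korn's inequality $\|v\|_{H^1}\le C\|\nabla v+\nabla v^T\|_{L^2}$ holds for the functions $v\in H^1(\Omega\setminus\Gamma_0;\R^3)$ that vanish on $\partial_D\Omega$.

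Let $\T$ be a circle. An \emph{admissible evolution} is a $C^{1,\alpha}$ embedding $X\colon[0,T]\times\T\to\Omega$ such that $X(0,\cdot)$ parametrizes $\Lambda_0$, $X(t,y)\notin\Gamma_0$ for $t>0$, and $\partial_tX(0,y)$ is tangent to $\Gamma_0$ with $\partial_tX\cdot m>0$. We put
\[
\Gamma_t:=\Gamma_0\cup X([0,t]\times\T)\,,\qquad \Lambda_t:=X(t,\T)\,,\qquad V:=\partial_tX\cdot m\,.
\]
Each $\Gamma_t$ again satisfies (H1) and (H2). The displacement $u_t$ minimizes $\int_{\Omega\setminus\Gamma_t}\C\nabla u:\nabla u$ among the $u\in H^1(\Omega\setminus\Gamma_t;\R^3)$ with $u=g(t)$ on $\partial_D\Omega$, and $\sigma=\C\nabla u_t$. We write $K:=(\Kb,\Kc,\Ka)$. The limit \eqref{sif} exists and is of class $C^{0,\alpha}$ along the front, as we shall see in Theorem \ref{expansion}. The remaining assumptions are the following.
\begin{itemize}
\item[(H3)] On $\Lambda_0$ we have $\Ka>0$, $\Kb=0$, and $|\Kc|<\rho_*\Ka$.
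\item[(H4)] In a neighborhood of the values taken by $G$ on $\Lambda_0$, the function $\psi$ is of class $C^3$, with $\psi>0$ and $\psi'>0$.
\end{itemize}

\section{Flattening the Front}

Let $\Sigma_t:=\{x:\,x_3=0,\ x_1\le t\}$. We call the line $\{x_1=t,\ x_3=0\}$ its edge.

\begin{lemma}\label{chart}
Let $V_0\in C^{0,\alpha}(\Lambda_0)$ be positive. There exist a circle $\T=\R/L\mathbb Z$, a number $\delta_0>0$, and a $C^{1,\alpha}$ diffeomorphism $\Phi$ of $[-\delta_0,\delta_0]\times\T\times[-\delta_0,\delta_0]$ onto a neighborhood of $\Lambda_0$ such that $\Phi^{-1}(\Gamma_0)$ is the part of $\Sigma_0$ in this set and
\[
\nabla\Phi(0,y,0)=V_0R\,,\qquad R:=(m\,|\,\tau\,|\,n)\,.
\]
\end{lemma}

\begin{proof}
Take a $C^{1,\alpha}$ embedding $Y$ of a neighborhood of $\{0\}\times\T$ whose half $\{t\le0\}$ parametrizes a collar of $\Lambda_0$ in $\Gamma_0$. We choose the parameter $y$ so that $\partial_yY(0,y)=V_0\tau$. Let $f\in C^{0,\alpha}(\T;\R^2)$ solve $\nabla Y(0,y)f(y)=V_0m$, and set
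\[
\Phi(x):=Y\Big((0,x_2)+\int_0^{x_1}f(x_2+r)\,dr\Big)+\int_0^{x_3}(V_0n)(x_2+r)\,dr\,.
\]
Each integral is a difference of two values of a $C^{1,\alpha}$ primitive. The conclusion follows from the inverse function theorem.
\end{proof}

Under a change of variables with gradient $Q$, the tensor $\C$ becomes
\[
\A[Q]\xi:=(\det Q)\,\C(\xi Q^{-1})Q^{-T}.
\]
We allow $Q$ and the displacements to be complex valued, and we extend all products bilinearly. A function $v\in H^1(B\setminus\Sigma_t)$ is a \emph{solution in $(B,\Sigma_t)$ with coefficient $\A$ and source $F$} if
\[
\int_B(\A\nabla v-F):\nabla\varphi\,dx=0
\]
for all $\varphi\in H^1(B\setminus\Sigma_t)$ vanishing near $\partial B$. When no source is mentioned, $F=0$. Balls $B_r$ are centered on the edge, and
\[
|F|_r:=r^{-1}\|F\|_{L^2(B_r)}\,.
\]
The quantity $|\nabla v|_r$ is invariant under the scaling $v\mapsto T^{-1/2}v(T\,\cdot)$, $r\mapsto r/T$.

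Let $S[K]$ be the classical singular solution in $(\R^3,\Sigma_0)$ with coefficient $\C$. It is linear in $K$, independent of $x_2$, homogeneous of degree $1/2$, and its stress satisfies $\sigma e_3=Kx_1^{-1/2}$ on $\{x_3=0,\ x_1>0\}$.

Fix a compact set $\mathcal Q$ of real matrices with positive determinant. For $Q\in\mathcal Q$ let $R(Q)=(m\,|\,\tau\,|\,n)$ be the rotation with $\tau$ along $Qe_2$ and $n$ along $Qe_1\times Qe_2$. Define
\[
S_Q[K](x):=R(Q)\,S[K]\big(R(Q)^TQx\big)\,.
\]
This function is independent of $x_2$, homogeneous of degree $1/2$, and a solution with coefficient $\A[Q]$. For $s>0$,
\begin{equation}\label{piola}
(\A[Q]\nabla S_Q[K])(s,y,0)\,e_3=s^{-1/2}J(Q)R(Q)K\,,\qquad J(Q):=\big(|Qe_1\times Qe_2|\,|Qe_2|\big)^{1/2}.
\end{equation}
Since $S[K]$ is real analytic in the polar angle on $[-\pi,\pi]$, all these objects extend holomorphically to the complex $\varepsilon$-neighborhood $\mathcal Q_\varepsilon$ of $\mathcal Q$, for $\varepsilon$ small. The properties just listed persist by analytic continuation, and $|\nabla S_Q[K]|_r$ is comparable to $|K|$.

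\begin{lemma}\label{model}
Let $Q\in\mathcal Q$ and $\beta<1/2$, and let $v$ be a solution in $(B_1,\Sigma_0)$ with coefficient $\A[Q]$. Then there exists $K$ such that
\[
|K|+r^{-\beta}|\nabla v-\nabla S_Q[K]|_r\le C\|\nabla v\|_{L^2(B_1)}\qquad\text{for }0<r\le1\,.
\]
\end{lemma}

\begin{proof}
By a linear change of variables we may take $Q=I$. Let $\|\nabla v\|_{L^2(B_1)}=1$. Difference quotients in $x_2$ and Korn's inequality bound every derivative $\partial_2^jv$, $j\geq1$, in $H^1(B_{3/4}\setminus\Sigma_0)$. Hence, for each $x_2$ near $0$, the restriction of $v$ to the slit disk in the variables $(x_1,x_3)$ solves the plane strain and antiplane problems with bounded data: a body force in $L^2$, and a source in $H^1$, hence in every $L^q$ with $q<\infty$.

For both planar problems the positive singular exponents are the multiples of $1/2$. By the theory of corner singularities (\cite{Gr,KMR}), there exists $K(x_2)$ such that the planar gradient of $v-S[K(x_2)]$ has $L^2$ norm at most $Cr^{1/2+\beta}$ on the disk of radius $r$. The same bound holds for $\partial_2v\in L^q$, with $q$ large. Applying the expansion to $\partial_2v$ shows that $K(\cdot)$ is Lipschitz continuous. We conclude by integrating in $x_2$, with $K=K(0)$.
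\end{proof}

\section{Regularity at the Front}

In this section the coefficient is $\A[Q(\cdot)]$, where $Q(\cdot)$ takes values in $\mathcal Q_\varepsilon$ and has $C^{0,\alpha}$ seminorm at most $M$. The number $\varepsilon$ depends only on $\mathcal Q$, $\C$, and $\alpha$. The constants $C$ may also depend on $M$.

\begin{theorem}\label{expansion}
Let $v$ be a solution in $(B_1,\Sigma_0)$ with source $F$, and let $\varepsilon$ be small. Then
\begin{equation}\label{morrey}
|\nabla v|_r\le C\Big(\|\nabla v\|_{L^2(B_1)}+\int_r^1|F|_s\,\frac{ds}s\Big)\qquad\text{for }0<r\le1\,.
\end{equation}
If $F=0$, then for every point $x$ of the edge in $B_{1/2}$ there exists a unique $K(x)$ such that
\begin{equation}\label{exp}
\|\nabla v-\nabla S_{Q(x)}[K(x)](\cdot-x)\|_{L^2(B_r(x))}\le Cr^{1+\alpha}\|\nabla v\|_{L^2(B_1)}\qquad\text{for }r\le1/2\,.
\end{equation}
Moreover, $\|K\|_{C^{0,\alpha}}\le C\|\nabla v\|_{L^2(B_1)}$ and, for $0<s\le1/4$,
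\begin{equation}\label{traction}
\big|s^{1/2}(\A[Q]\nabla v)(x+se_1)e_3-J(Q(x))R(Q(x))K(x)\big|\le Cs^\alpha\|\nabla v\|_{L^2(B_1)}\,.
\end{equation}
\end{theorem}

\begin{proof}
\textbf{Step 1: Decay of the excess.} Fix $\alpha<\beta<\beta'<1/2$. Write $Q=Q(0)$ and choose $Q_0\in\mathcal Q$ with $|Q-Q_0|\le\varepsilon$. Let
\[
e(r):=\min_K|\nabla v-\nabla S_Q[K]|_r\,,
\]
and let $K_r$ be the minimizer. The function $\tilde v:=v-S_Q[K_r]$ is a solution with the constant coefficient $\A[Q_0]$ and source
\[
\tilde F:=F+(\A[Q]-\A[Q(\cdot)])\nabla v+(\A[Q_0]-\A[Q])\nabla\tilde v\,.
\]
Let $w$ be the solution in $(B_r,\Sigma_0)$ with coefficient $\A[Q_0]$, no source, and $w=\tilde v$ on $\partial B_r$. Korn's inequality in the two half-spaces gives $|\nabla\tilde v-\nabla w|_r\le C|\tilde F|_r$. We apply Lemma \ref{model} to $w$ and replace $S_{Q_0}$ by $S_Q$. For $0<\theta\le1/2$ this yields
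\[
e(\theta r)\le C\theta^{\beta'}e(r)+C\theta^{-1}\big(\varepsilon e(r)+Mr^\alpha|\nabla v|_r+|F|_r\big)\,.
\]
Choose first $\theta$ and then $\varepsilon$ so that the total coefficient of $e(r)$ is at most $\theta^\beta$. With $r_j:=\theta^j/2$, $e_j:=e(r_j)$, and $K_j:=K_{r_j}$, we obtain
\begin{equation}\label{iter}
e_{j+1}\le\theta^\beta e_j+Cr_j^\alpha(e_j+|K_j|)+C|F|_{r_j}\,,\qquad |K_{j+1}-K_j|\le C_0e_j\,.
\end{equation}

\textbf{Step 2: Iteration.} The numbers $n_j:=|K_j|+C_0(1-\theta^\beta)^{-1}e_j$ satisfy
\[
n_{j+1}\le(1+Cr_j^\alpha)n_j+C|F|_{r_j}\,.
\]
Since $\sum_jr_j^\alpha<\infty$ and $|\nabla v|_{r_j}\le Cn_j$, this proves \eqref{morrey}.

Let $F=0$ and $\|\nabla v\|_{L^2(B_1)}=1$. Then $n_j\le C$, and \eqref{iter} gives $e_j\le Cr_j^\alpha$ because $\beta>\alpha$. Hence $K_j$ converges at the rate $r_j^\alpha$, which proves \eqref{exp} at the origin. The other points are treated in the same way. Comparing \eqref{exp} at two points, on a ball whose radius is their distance, gives the H\"older bound. Finally, the ball $B_{s/2}(x+se_1)$ does not meet $\Sigma_0$. The interior Schauder estimate for $v-S_{Q(x)}[K(x)](\cdot-x)$ in this ball, together with \eqref{piola} and \eqref{exp}, gives \eqref{traction}.
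\end{proof}

When $Q$ is the gradient of a real chart and $v$ is the displacement in that chart, the same Schauder estimate shows that $K$ is the vector defined in \eqref{sif}. In particular, it does not depend on the chart.

Next we let the front move. To close a strip of the crack we use the odd part
\[
v^o(x):=\tfrac12\big(v(x_1,x_2,x_3)-v(x_1,x_2,-x_3)\big)\,.
\]
Let $\zeta_d(x_1,x_3)$ be a cutoff equal to $1$ for $|x_1|,|x_3|\le2d$ and supported in $\{|x_1|,|x_3|\le3d\}$, with $|\nabla\zeta_d|\le C/d$. If $v$ jumps only on $\Sigma_0$, then $v-\zeta_dv^o$ jumps only on $\Sigma_{-d}$. Since $v^o$ vanishes on $\{x_3=0,\ x_1>0\}$, Poincar\'e's inequality gives
\begin{equation}\label{close}
\|\nabla(\zeta_dv^o)\|_{L^2(D)}\le C\|\nabla v\|_{L^2(D)}
\end{equation}
on every cube $D$ of side $6d$ centered on the edge.

\begin{theorem}\label{move}
Let $0<d\le1/100$. Let $v$ and $v'$ be solutions in $(B_1,\Sigma_0)$ and $(B_1,\Sigma_{-d})$, with factors $K$ at $0$ and $K'$ at $-de_1$, respectively. Then
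\[
|K-K'|\le Cd^\alpha\|\nabla v\|_{L^2(B_1)}+C\|\nabla v-\nabla v'\|_{L^2(B_1)}\,.
\]
\end{theorem}

\begin{proof}
The case $\nabla v=0$ follows from Theorem \ref{expansion}, so let $\|\nabla v\|_{L^2(B_1)}=1$. Put $\delta:=\|\nabla v-\nabla v'\|_{L^2(B_1)}$, $S:=S_{Q(0)}[K]$, $S_d:=S(\cdot+de_1)$, and
\[
z:=v+(S_d-S)-\zeta_d(v-S)^o.
\]
The function $z$ jumps only on $\Sigma_{-d}$. A test function for $\Sigma_{-d}$ is also admissible for $v$, $S$, and $S_d$. Therefore $z$ is a solution for $\Sigma_{-d}$ with source
\[
F:=(\A[Q(\cdot)]-\A[Q(0)])\nabla(S_d-S)-\A[Q(\cdot)]\nabla\big(\zeta_d(v-S)^o\big)\,.
\]

In the rest of the proof balls are centered at $-de_1$, and $d\le r\le1/4$. By homogeneity, $\nabla(S_d-S)$ has $L^2$ norm at most $Cd^{1/2}$ on each plane $\{x_2=\text{const}\}$. By Theorem \ref{expansion}, $\nabla(v-S)$ has $L^2$ norm at most $Cdr^\alpha$ on each of the $O(r/d)$ cubes in \eqref{close} needed to cover the part of $\operatorname{supp}\zeta_d$ in $B_r$. Hence $\|F\|_{L^2(B_r)}\le Cd^{1/2}r^{1/2+\alpha}$. Since $\alpha<1/2$,
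\[
\int_d^{1/4}|F|_r\,\frac{dr}r\le Cd^{1/2}\int_d^\infty r^{\alpha-3/2}\,dr\le Cd^\alpha.
\]
The same bounds give $\|\nabla v'-\nabla z\|_{L^2(B_{1/4})}\le\delta+Cd^{1/2}$. Applying \eqref{morrey} to $v'-z$, we find
\[
|\nabla v'-\nabla z|_d\le C(\delta+d^\alpha)\,.
\]

In $B_d$ the function $z-S_d$ is the even part of $v-S$, so $|\nabla z-\nabla S_d|_d\le Cd^\alpha$. On the other hand, by \eqref{exp},
\[
|\nabla v'-\nabla S_{Q(-de_1)}[K'](\cdot+de_1)|_d\le Cd^\alpha(1+\delta)\,.
\]
We combine the last three estimates and use $|Q(-de_1)-Q(0)|\le Md^\alpha$ to conclude.
\end{proof}

For a function $f$ of $(t,y)$ we denote by $\|f\|_{y_0}$ its $C^{0,\alpha}$ norm on $[0,1]\times[y_0-1,y_0+1]$.

\begin{corollary}\label{family}
Let $D:=(-2,2)\times(y_0-2,y_0+2)\times(-2,2)$. For $t\in[0,1]$ let $v_t$ be a solution in $(D,\Sigma_t)$, with a coefficient independent of $t$. Assume that
\[
\|\nabla v_t\|_{L^2(D)}\le\delta\le M\,,\qquad\|\nabla v_t-\nabla v_{t'}\|_{L^2(D)}\le M|t-t'|^{1/2}.
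\]
Then the factor $K(t,y)$ of $v_t$ at $(t,y,0)$ satisfies $\|K\|_{y_0}\le C\delta^{1-2\alpha}$.
\end{corollary}

\begin{proof}
Use Theorems \ref{expansion} and \ref{move} and the inequality $\min\{\delta,d^{1/2}\}\le\delta^{1-2\alpha}d^\alpha$.
\end{proof}

\section{Global Estimates}

By Lemma \ref{chart} with $V_0=1$ and Theorem \ref{expansion}, the initial factors are of class $C^{0,\alpha}$ on $\Lambda_0$. We may thus fix, once and for all, the chart $\Phi$ corresponding to $V_0=\psi(G)$, and we let $\mathcal Q$ be the range of $\nabla\Phi$. The \emph{reference evolution}
\[
X^0(t,y):=\Phi(t,y,0)\,,\qquad 0\le t\le\delta_0/8\,,
\]
satisfies \eqref{law} at $t=0$. Let $u_t^0$ and $K^0$ be its displacement and its factors. The energy spaces increase with $t$, so Korn's inequality holds with a uniform constant.

Let $t'=t-d$. By \eqref{morrey} and \eqref{close}, closing the strip $\{t'<x_1<t\}$ changes $u_t^0$ by $O(d^{1/2})$ in $H^1$. By C\'ea's lemma and the Lipschitz continuity of $g$, we get $\|\nabla u_t^0-\nabla u^0_{t'}\|_{L^2}\le Cd^{1/2}$. Corollary \ref{family}, after a fixed dilation, then gives
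\begin{equation}\label{K0}
K^0\in C^{0,\alpha}([0,\delta_0/8]\times\T)\,.
\end{equation}

We now pass to the scale of a short time interval $[0,T]$. We divide lengths and times by $T$, and displacements by $T^{1/2}$. Velocities and stress intensity factors do not change. The chart becomes $\Phi^T(x):=\Phi(Tx)/T$, the circle becomes $\T_T:=\R/(L/T)\mathbb Z$, and $t$ ranges over $[0,1]$. We keep the symbols $X^0$, $u^0_t$, and $K^0$ for the rescaled objects. From now on $T$ is small and all constants are independent of $T$.

Let $\mathcal W$ be the space of complex vector fields of class $C^{1,\alpha}$ supported in the tube $\mathcal T:=\{|x_1|\le4,\ |x_3|\le4\}$, with the $C^{1,\alpha}$ norm. For $W\in\mathcal W$ put
\[
\A^W:=\A[\nabla\Phi^T+\nabla W]\,.
\]
Let $u_t^W$ solve the equilibrium problem of the reference evolution with $\A^0$ replaced by $\A^W$ in $\mathcal T$. For $\|W\|\le\varepsilon_0$, with $\varepsilon_0$ small, it is well defined by the Lax--Milgram lemma, and it is holomorphic in $W$. Let $K^W(t,y)$ be its factor at $(t,y,0)$. If $W$ is real and vanishes for $x_1\le0$, then $K^W$ is the factor of the admissible evolution $(\Phi^T+W)(t,y,0)$.

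\begin{theorem}\label{bounds}
For $\varepsilon_0$ small, $W\mapsto K^W$ is a bounded holomorphic map from $\{\|W\|<\varepsilon_0\}$ into $C^{0,\alpha}([0,1]\times\T_T)$, with a bound independent of $T$. If $W=0$ for $|x_2-y_0|\le N$, with $N\ge10$, then
\begin{equation}\label{tail}
\|K^W-K^0\|_{y_0}\le CN^{-\gamma},\qquad\gamma:=(1-2\alpha)/4\,.
\end{equation}
\end{theorem}

We begin with a weighted energy estimate. Let $D(y):=\mathcal T\cap\{|x_2-y|\le4\}$ and
\[
\mathcal N_{y_0}(F):=\sup_{y\in\T_T}(1+|y-y_0|)^{-1/4}\|F\|_{L^2(D(y))}\,.
\]

\begin{lemma}\label{weighted}
Let $v$ solve the problem with coefficient $\A^W$, crack $\Sigma_t$, zero datum on $\partial_D\Omega$, and a source $F$ supported in $\mathcal T$. If $\varepsilon_0$ is small, then $\mathcal N_{y_0}(\nabla v)\le C\mathcal N_{y_0}(F)$ for every $y_0$.
\end{lemma}

\begin{proof}
Assume first that $W=0$. On balls centered at $(t,y_1,0)$ with radius $s\ge1$ we have
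\[
\|F\|_{L^2(B_s)}\le Cs^{3/4}\mathcal N_{y_1}(F)\,.
\]
By Korn's inequality, the $L^2$ norm of $\nabla v$ on the whole rescaled body is at most $CT^{-3/4}\mathcal N_{y_1}(F)$. We apply \eqref{morrey}, suitably scaled, between the radii $10$ and $c/T$. This gives
\[
\|\nabla v\|_{L^2(D(y_1))}\le C\Big(T^{1/4}+\int_1^\infty s^{-5/4}ds\Big)\mathcal N_{y_1}(F)\le C(1+|y_1-y_0|)^{1/4}\mathcal N_{y_0}(F)\,.
\]
For general $W$ we add $(\A^0-\A^W)\nabla v$ to the source. This term is supported in $\mathcal T$, and its contribution $C\varepsilon_0\mathcal N_{y_0}(\nabla v)$ is finite and can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bounds}]
By \eqref{morrey}, $\|\nabla u_t^0\|_{L^2(D(y))}\le C$ for all $y$. The difference $u_t^W-u_t^0$ has the source $(\A^0-\A^W)\nabla u_t^0$, so by Lemma \ref{weighted} the same bound holds for $u^W_t$. If $W=0$ for $|x_2-y_0|\le N$, the lemma gives in addition
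\begin{equation}\label{far}
\|\nabla u_t^W-\nabla u_t^0\|_{L^2(D(y_0))}\le CN^{-1/4}.
\end{equation}

Let $t'=t-d$, with $d$ small, and suppose first that the load is the same at the two times. Put $w:=\zeta_d(u^W_t)^o$, with $\zeta_d$ centered at the edge of $\Sigma_t$. By \eqref{morrey} and \eqref{close}, $\|\nabla w\|_{L^2(D(y))}\le Cd^{1/2}$. The function $u^W_{t'}-(u_t^W-w)$ jumps only on $\Sigma_{t'}$ and has the source $\A^W\nabla w$. Hence, by Lemma \ref{weighted},
\begin{equation}\label{half}
\|\nabla u_t^W-\nabla u_{t'}^W\|_{L^2(D(y))}\le C|t-t'|^{1/2}.
\end{equation}
By linearity, the change of the load adds at most $CTd$ to this bound.

Corollary \ref{family} now bounds $K^W$ in $C^{0,\alpha}$. Applied to $u_t^W-u_t^0$, with \eqref{far}, it gives \eqref{tail}. By \eqref{traction}, each value $K^W(t,y)$ is a uniform limit of holomorphic functions of $W$. Together with the $C^{0,\alpha}$ bound, this implies holomorphy with values in $C^{0,\alpha}$.
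\end{proof}

Next we freeze the data at a point $y_0$. Let $Q_0:=\nabla\Phi^T(0,y_0,0)$ and
\[
S_t:=S_{Q_0}[K^0(0,y_0)](\cdot-te_1)\,.
\]
For a small $W\in C_c^{1,\alpha}(\R^3)$, consider the solution $\bar u_t^W=S_t+\bar v_t$ in $(\R^3,\Sigma_t)$ with coefficient $\A[Q_0+\nabla W]$ and $\nabla\bar v_t\in L^2$. Thus $\bar v_t$ has the compactly supported source
\[
\bar F_t:=(\A[Q_0]-\A[Q_0+\nabla W])\nabla S_t\,.
\]
It exists and is unique up to constants, by Korn's inequality in half-spaces. Let $\bar K^W(t,y)$ be the factor of $\bar u_t^W$.

Estimate \eqref{half} holds also for $\bar u^W_t$, with a constant depending on the support of $W$. Indeed, $\|\bar F_t-\bar F_{t'}\|_{L^2}\le Cd^{1/2}$. Moreover $\|\nabla(\zeta_d\bar v^o_t)\|_{L^2(\R^3)}\le Cd^{1/2}$, by \eqref{close} and by \eqref{morrey} applied to $\bar u_t^W$ near the support of $W$ and to $\bar v_t$ elsewhere. The energy estimate then gives $\|\nabla\bar v_t-\nabla\bar v_{t'}\|_{L^2}\le Cd^{1/2}$. As before, it follows that $\bar K^W$ is bounded and holomorphic in $W$, with values in $C^{0,\alpha}$.

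We write $\dot K[W]$ and $\dot{\bar K}[W]$ for the derivatives of $K^W$ and $\bar K^W$ at $0$ in the direction $W$.

\begin{theorem}\label{blowup}
Fix $N\ge1$. As $T\to0$,
\[
\sup_{|y-y_0|\le N}\|\dot K[W]-\dot{\bar K}[W]\|_y\to0\,,
\]
uniformly with respect to $y_0$ and to the fields $W\in\mathcal W$ with $\|W\|\le1$ and support in $\{|x_2-y_0|\le N\}$.
\end{theorem}

\begin{proof}
Let $\zeta\in C_c^\infty(\mathcal T)$ be equal to $1$ on $U:=\{|x_1|,|x_3|<3,\ |x_2-y_0|<N+3\}$. Let $Z$ be the product of $\zeta$ and the difference between $\Phi^T$ and its first-order Taylor polynomial at $(0,y_0,0)$. Then $\|Z\|\le C_NT^\alpha$. For complex $z$ with $|z|\le\varepsilon_1$, where $\varepsilon_1>0$ is small and fixed, the functions $u_t^{zW}$ and $\bar u_t^{zW+Z}$ have the same coefficient in $U$. We claim that
\begin{equation}\label{claim}
\nabla u_t^{zW}-\nabla\bar u_t^{zW+Z}\to0\quad\text{in }L^2_{\rm loc}(U)\,,
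\end{equation}
uniformly in $y_0$, $t$, $z$, and $W$.

It suffices to check this along sequences. We translate $(t,y_0,0)$ to the origin and pass to a subsequence along which $t$, $Q_0$, and $K^0(0,y_0)$ converge, and $zW$ converges in $C^1$. By \eqref{exp} and \eqref{K0}, $\nabla u_t^0-\nabla S_t\to0$ in $L^2_{\rm loc}$. Hence $u_t^{zW}-u_t^0$ and $\bar v_t$ have sources with bounded supports and a common strong limit in $L^2$. Their coefficients have a common locally uniform limit, and their energies are bounded. So both converge weakly, up to constants, to the unique finite energy solution of the limit problem in $\R^3$. The difference in \eqref{claim} therefore tends to zero weakly. Since it is the gradient of a solution in $U$, Rellich's theorem and Caccioppoli's inequality prove the claim.

By \eqref{half}, \eqref{claim}, and Corollary \ref{family},
\[
\|K^{zW}-\bar K^{zW+Z}\|_y\to0\qquad\text{uniformly for }|y-y_0|\le N\,,\ |z|\le\varepsilon_1\,.
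\]
By holomorphy, $\|\bar K^{zW+Z}-\bar K^{zW}\|_y\le C_NT^\alpha$. Cauchy's formula in $z$ gives the conclusion.
\end{proof}

\section{The Linearized Problem}\label{sec:lin}

Since $Q_0=V_0R$ is a similarity, a rotation and a dilation reduce the computation of $\dot{\bar K}$ to the case $Q_0=I$. Let $k$ be the Fourier variable dual to $x_2$, and let $|D|$ be the multiplier $|k|$. We set
\[
c_0:=\frac{2-3\nu}{2-\nu}\,,\qquad\omega:=\frac{1-2\nu}{1-\nu}\,,
\]
and we define the operator $\mathcal M$, on the partial Fourier transforms, by
\[
(\mathcal Mh)(x_1,k):=ik\Big(\frac{|k|}{2\pi}\Big)^{1/2}\int_0^\infty s^{-1/2}e^{-|k|s}h(x_1-s,k)\,ds\,.
\]

\begin{theorem}\label{formula}
Let $Q_0=I$, and let the unperturbed factor be $K=(0,\Kc,\Ka)$. For $W\in C_c^{1,\alpha}(\R^3)$ let $a$ and $h$ be the traces of $W_1$ and $W_3$ on $\{x_3=0\}$. Then the components of $\dot{\bar K}[W]$, as functions of $(t,y)=(x_1,x_2)$, are
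\begin{equation}\label{MGW}
\begin{aligned}
\dot K_{\rm I}&=-\tfrac12\Ka|D|a-2\Kc\partial_2h+\omega\Kc\mathcal Mh\,,\\
\dot K_{\rm II}&=\tfrac12\Ka(\partial_1h+c_0|D|h)-\tfrac2{2-\nu}\Kc\partial_2a\,,\\
\dot K_{\rm III}&=-\tfrac{2+\nu}{2(2-\nu)}\Kc|D|a+\tfrac{2(1-\nu)^2}{2-\nu}\Ka\partial_2h\,.
\end{aligned}
\end{equation}
\end{theorem}

\begin{proof}
By translation we take $t=0$. We may also assume that $W$ is smooth, because mollifications converge in $C^{1,\alpha/2}$ and both sides are continuous in that norm.

\textbf{Step 1: Reduction to the plane of the crack.} Let $S=S[K]$ and $\sigma=\C\nabla S$. Write $[\cdot]$ and $\langle\cdot\rangle$ for the jump and the mean across $\{x_3=0\}$, and $x_\pm$ for the positive and negative parts of $x_1$. On that plane, the explicit form of $S$ gives
\[
\sigma e_3=Kx_+^{-1/2},\quad\langle\sigma_{11}\rangle=\Ka x_+^{-1/2},\quad\langle\sigma_{22}\rangle=2\nu\Ka x_+^{-1/2},\quad\langle\sigma_{12}\rangle=0\,,\quad[\sigma_{12}]=-2\Kc x_-^{-1/2},
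\]
and no other component of $\sigma$ jumps.

Let $\dot u$ be the derivative of $\bar u_0^{zW}$ at $z=0$. The derivative of $\A[I+z\nabla W]\nabla\bar u^{zW}_0$ is
\[
\dot\Pi=\C\nabla\dot u+\sigma\operatorname{div}W-\C(\nabla S\nabla W)-\sigma\nabla W^T\in L^2(\R^3)\,.
\]
It is divergence free. Its traction $\dot f:=\dot\Pi e_3\in\dot H^{-1/2}(\R^2)$ is the same on both sides of the plane and is supported in $\{x_1\ge0\}$. For $u':=\dot u-\nabla S\,W$, the identity $\operatorname{div}\sigma=0$ gives, in $\{x_3\ne0\}$,
\begin{equation}\label{euler}
(\C\nabla u')_{ij}=\dot\Pi_{ij}-\partial_l(W_l\sigma_{ij}-\sigma_{il}W_j)\,.
\end{equation}
The expression in parentheses is antisymmetric in $(j,l)$. Hence $u'$ solves the Lam\'e system in both half-spaces. Moreover, for $j=3$ only tangential derivatives appear, so \eqref{euler} has limits in the sense of distributions as $x_3\to0^\pm$.

The jump $\phi:=[u']$ is supported in $\{x_1\le0\}$. The mean traction of $u'$ is $f=\dot f-q$, where
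\[
q:=\partial_1\big(2Ux_+^{-1/2}\big)+\partial_2\big(W_2K-h(2\nu\Ka e_2+\Kc e_3)\big)x_+^{-1/2},\qquad U:=\tfrac12(aK-h\Ka e_1)\,.
\]
Thus $f$ is supported in $\{x_1\ge0\}$. The jump $j$ of the traction is tangential, and
\[
\operatorname{div}j=2\partial_1\partial_2([\sigma_{12}]h)=-4\Kc\,\partial_1\partial_2\big(hx_-^{-1/2}\big)\,.
\]
We apply the solutions of Boussinesq and Cerruti (\cite[Chapter 3]{Jo}) in $\{\pm x_3>\epsilon\}$ and let $\epsilon\to0$. In terms of the Fourier variable $\xi\in\R^2$, this gives
\begin{equation}\label{BC}
\mu|\xi|\hat\phi_\parallel=-2\Big(I-\nu\frac{\xi\otimes\xi}{|\xi|^2}\Big)\hat f_\parallel\,,\qquad
\mu|\xi|\hat\phi_3=-2(1-\nu)\hat f_3+\frac{1-2\nu}{2|\xi|}\,\widehat{\operatorname{div}j}\,,
\end{equation}
where $\parallel$ denotes the first two components.

\textbf{Step 2: The Wiener--Hopf problem.} Fix $\xi_2=k\ne0$ and put $p=i\xi_1$, so that $|\xi|^2=(|k|+p)(|k|-p)$. Let $U_0$ be the value of $U$ at $x_1=0$. With $x_+^{-3/2}$ understood as a finite part, consider
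\[
f^*:=\big(U_0x_+^{-3/2}+Bx_+^{-1/2}\big)e^{-|k|x_1},\qquad
\hat f^*=\sqrt\pi\,(p+|k|)^{-1/2}\big(B-2(p+|k|)U_0\big)\,.
\]
Let $\phi^*$ be obtained from $f^*$ and $j$ through \eqref{BC}. Then $\hat\phi^*$ extends to $\{\operatorname{Re}p<0\}$ with polynomial growth, and its only possible singularity there is a pole at $p=-|k|$. At that point $\xi=|k|\ell$, where $\ell:=(i,\operatorname{sgn}k)$ satisfies $\ell\cdot\ell=0$.

If $B_\parallel=b_0\ell$, then $\xi\cdot B_\parallel=b_0(p+|k|)$. So the pole of $\hat\phi^*_\parallel$ is simple, with residue proportional to $b_0(1-\nu/2)+\nu|k|\,\ell\cdot U_{0\parallel}$. The residue of $\mu\hat\phi_3^*$ is
\[
-2(1-\nu)\Big(\frac{\pi}{2|k|}\Big)^{1/2}B_3+(1-2\nu)\Kc\,ik\int_0^\infty s^{-1/2}e^{-|k|s}h(-s,k)\,ds\,.
\]
Both residues vanish if
\begin{equation}\label{B}
B_\parallel=-\frac{2\nu}{2-\nu}\,|k|\,(\ell\cdot U_{0\parallel})\,\ell\,,\qquad B_3=\omega\Kc(\mathcal Mh)(0,k)\,.
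\end{equation}
With this choice, $\phi^*$ is supported in $\{x_1\le0\}$ by the Paley--Wiener theorem.

The terms in $x_+^{-3/2}$ cancel in $f^*+q$. Hence, for a.e.\ $k$, the difference $f-f^*=\dot f-(f^*+q)$ belongs to $H^{-1/2}(\R)$, and it is supported in $\{x_1\ge0\}$. By \eqref{BC}, $\phi-\phi^*$ is its image under a negative definite multiplier of order $-1$. This image belongs to $H^{1/2}(\R)$ and is supported in $\{x_1\le0\}$. The duality product of the two is therefore zero, and so $f=f^*$.

\textbf{Step 3: The factors.} It follows that, as $x_1\to0^+$,
\[
x_1^{1/2}\dot f\to B-|k|U_0+\partial_1U+ik\big(W_2K-h(2\nu\Ka e_2+\Kc e_3)\big)\,.
\]
By \eqref{traction} and Cauchy's formula, this limit is the derivative of $JRK$. The derivatives of $J$, $\tau$, and $n$ are
\[
\dot J=\tfrac12\partial_1a+ikW_2\,,\qquad\dot\tau=ika\,e_1+ikh\,e_3\,,\qquad\dot n=-\partial_1h\,e_1-ikh\,e_2\,.
\]
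Solving for the derivative of $K$, we obtain
\begin{align*}
\dot K_{\rm II}&=B_1+\tfrac12\Ka(|k|h+\partial_1h)-\Kc\,ika\,,\\
\dot K_{\rm III}&=B_2-\tfrac12\Kc|k|a+(1-2\nu)\Ka\,ikh\,,\\
\dot K_{\rm I}&=B_3-\tfrac12\Ka|k|a-2\Kc\,ikh\,.
\end{align*}
By \eqref{B},
\[
B_1=-\tfrac\nu{2-\nu}(\Ka|k|h+\Kc\,ika)\,,\qquad B_2=\tfrac\nu{2-\nu}(\Ka\,ikh-\Kc|k|a)\,,
\]
and \eqref{MGW} follows.
\end{proof}

In the same variables, the derivative of $V$ is $V_0\partial_1a$. Put
\[
\rho:=\frac{\Kc}{\Ka}\,,\qquad\kappa:=\frac{2\psi'(G)\Ka^2}{V_0}>0\,,\qquad b:=1+\frac{(2+\nu)\rho^2}{(2-\nu)(1-\nu)}\,.
\]
By \eqref{MGW}, the linearization of $\big((V-\psi(G))/V_0,\ \Kb/\Ka\big)$ is an operator $P$ acting on $(a,h)$. If $\lambda$ is the Laplace variable dual to $x_1$ and $z:=\lambda/|k|$, its symbol is
\[
P(\lambda,k)=\begin{pmatrix}\lambda+\frac12\kappa b|k|&\kappa\rho\,ik\,e(z)\\[3pt]-\frac{2\rho}{2-\nu}\,ik&\frac12(\lambda+c_0|k|)\end{pmatrix},\qquad e(z):=\frac2{2-\nu}-\frac{\omega}{\sqrt{2(1+z)}}\,.
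\]

Let $\mathcal X$ and $\mathcal Y$ be the spaces of $\R^2$-valued functions of class $C^{1,\alpha}$ and $C^{0,\alpha}$, respectively, on $(-\infty,1]\times\T_T$ that vanish for $t\le0$. Let $\mathcal X_\infty$ and $\mathcal Y_\infty$ be the corresponding spaces of functions with finite norm on $(-\infty,1]\times\R$.

\begin{theorem}\label{frozen}
If $|\rho|<\rho_*$, then $P$ is an isomorphism of $\mathcal X_\infty$ onto $\mathcal Y_\infty$. The norms of $P$ and $P^{-1}$ are locally bounded functions of $(\kappa,\rho)$.
\end{theorem}

\begin{proof}
\textbf{Step 1:} We claim that $\det P\ne0$ when $\operatorname{Re}\lambda\ge0$ and $(\lambda,k)\ne0$. For $k=0$ the determinant is $\lambda^2/2$. For $k\ne0$ it equals $\frac14\kappa k^2\Delta(z)$, where
\[
\Delta(z):=\Big(\frac{2z}\kappa+b\Big)(z+c_0)-\frac{8\rho^2}{2-\nu}\,e(z)\,.
\]
The identity $16(1-\nu)-(2+\nu)(2-3\nu)=3(2-\nu)^2$ gives
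\begin{equation}\label{D0}
\Delta(0)=c_0(1-\rho^2\chi_1)>0\,.
\end{equation}
For $z\ne0$ we write
\[
\frac{\Delta(z)}z=\frac{\Delta(0)}z+\frac{2(z+c_0)}\kappa+b-\frac{2\sqrt2\,\omega\rho^2}{2-\nu}\int_0^1(1+sz)^{-3/2}ds\,.
\]
If $\operatorname{Re}z\ge0$, the integral has modulus at most $1$. The real part of the right-hand side is then at least $2c_0/\kappa+1-\rho^2\chi_2>0$. This proves the claim.

\textbf{Step 2:} The symbol is homogeneous of degree one. Its only singularities away from the origin come from the factors $|k|$ and $k|k|^{1/2}$, which belong to $H^{5/4}_{\rm loc}(\R^2)$. This space is an algebra, and it is stable under composition with smooth functions. By Step 1, the functions $P(\epsilon+i\xi_1,k)^{\pm1}$ are thus bounded in $H^{5/4}$ on every fixed annulus, uniformly for $0\le\epsilon\le1$. For $\epsilon=1$ the same holds on balls.

Functions in $H^{5/4}(\R^2)$ are Fourier transforms of integrable functions. The Littlewood--Paley characterization of H\"older spaces now shows that the multiplier $P(1+i\xi_1,k)$, which represents $e^{-t}Pe^t$, is an isomorphism of $C^{1,\alpha}(\R^2)$ onto $C^{0,\alpha}(\R^2)$. The symbols $P^{\pm1}$ are holomorphic in $\lambda$, with polynomial bounds for $\operatorname{Re}\lambda\ge1$, so their kernels are supported in $\{t\ge0\}$. To conclude, we extend the data to functions supported in $\{0\le t\le2\}$, apply the multipliers, and restrict to $\{t\le1\}$.
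\end{proof}

\begin{remark}\label{sharp}
For $\nu\ge1/30$ the numerator of $\chi_1$ in \eqref{rho} is positive. It exceeds that of $\chi_2$ by $8-2\nu-6\sqrt2(1-2\nu)>0$, and its denominator is the smaller one. Hence $\rho_*=\chi_1^{-1/2}$. If $|\rho|>\rho_*$, then $\Delta(0)<0$ by \eqref{D0}, so $\Delta$ has a zero $z>0$, whatever the value of $\kappa$. The linearized system then has solutions proportional to $e^{z|k|x_1+ikx_2}$ for every $k$.
\end{remark}

\section{Solution of the Evolution Problem}

Choose smooth vector fields $\tilde m$ and $\tilde n$ on $\T$, uniformly so close to $m$ and $n$ that $\tilde m$, $\tau$, $\tilde n$ are linearly independent. In the rescaled variables we look for a solution of the form
\begin{equation}\label{ansatz}
X=X^0+w_1\tilde m+w_2\tilde n\,,\qquad w\in\mathcal X\,.
\end{equation}
We extend $w$ to $t>1$ by a higher order reflection and a cutoff in $t$, and we multiply $w_1\tilde m+w_2\tilde n$ by a cutoff in $x_3$. This defines a bounded linear map $w\mapsto W(w)\in\mathcal W$, which is local in $y$. For small $w$ the evolution \eqref{ansatz} is admissible, and its factor is $K^{W(w)}$. We set
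\[
\mathcal F(w):=\big(V-\psi(G),\ \Kb\big)\quad\text{for }0\le t\le1\,.
\]
At $t=0$ the crack and the velocity do not depend on $w$, so $\mathcal F(w)$ vanishes there. We extend it by zero for $t<0$ and regard it as an element of $\mathcal Y$.

By Theorem \ref{bounds}, Cauchy's estimates, and (H4), the map $\mathcal F$ is differentiable on a ball of $\mathcal X$ whose radius is independent of $T$. With $\mathcal L:=D\mathcal F(0)$, and using also \eqref{K0}, we have
\begin{equation}\label{F}
\|\mathcal L\|\le C\,,\qquad\|D\mathcal F(w)-\mathcal L\|\le C\|w\|_{\mathcal X}\,,\qquad\|\mathcal F(0)\|_{\mathcal Y}\le CT^\alpha.
\end{equation}

\begin{theorem}\label{inverse}
For $T$ small, $\mathcal L\colon\mathcal X\to\mathcal Y$ is invertible, and $\|\mathcal L^{-1}\|$ is bounded independently of $T$.
\end{theorem}

\begin{proof}
For $y_0\in\T_T$ let $P_{y_0}$ be the linearization of $\mathcal F$ with the data frozen at $(0,y_0)$. It is the operator $P$ with the parameters $(\kappa,\rho)$ of that point, multiplied on the left by $\operatorname{diag}(1,\Ka/V_0)$. On the right it is multiplied by the invertible matrix which sends $w$ to the components of $w_1\tilde m+w_2\tilde n$ along $m$ and $n$. By (H3), (H4), and Theorem \ref{frozen}, the operators $P_{y_0}^{\pm1}$ are uniformly bounded. Below, functions supported in a short arc of $\T_T$ are also regarded as functions on the line.

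\textbf{Step 1: Localization.} Let $\mathcal S$ be $\mathcal L$ or one of the operators $P_{y_0}$, and let $N\ge10$. Then
\begin{equation}\label{a}
\|\mathcal Sw\|_y\le CN^{-\gamma}\|w\|\qquad\text{if $w$ vanishes within distance $N$ of $y$.}
\end{equation}
For $\mathcal L$ this follows from \eqref{tail} and Cauchy's formula. For $P_{y_0}$ it holds because the kernels in $y$ of $|k|$ and $k|k|^{1/2}e^{-s|k|}$ are $O(|y|^{-2})$ at infinity, uniformly for $s\in[0,1]$, and because $P_{y_0}$ commutes with translations.

If $\zeta=\zeta(y)$ satisfies $|\zeta^{(i)}|\le CN^{-i}$ for $i\le2$, and $N$ is large, then
\begin{equation}\label{b}
\|\mathcal S(\zeta w)-\zeta\mathcal Sw\|\le CN^{-\gamma/2}\|w\|\,.
\end{equation}
Indeed, to estimate the left-hand side near a point $y$ we may subtract the constant $\zeta(y)$ from $\zeta$. The second term is then $O(N^{-1})\|w\|$ there. We split $\zeta w$ by a cutoff at distance $N^{1/2}$ from $y$. The near part has norm $O(N^{-1/2})\|w\|$, and \eqref{a} applies to the far part.

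Finally, let $N$ be fixed and let $w$ be supported within distance $N$ of $y_0$. By Theorems \ref{blowup} and \ref{formula}, and by the H\"older continuity of $K^0$, $\nabla\Phi$, $\tilde m$, and $\tilde n$ before rescaling,
\begin{equation}\label{c}
\sup_{|y-y_0|\le3N}\|\mathcal Lw-P_{y_0}w\|_y\le o(1)\|w\|\qquad\text{as }T\to0\,,
\end{equation}
uniformly in $y_0$.

\textbf{Step 2: A priori estimate.} Let $\zeta$ be as in \eqref{b}, equal to $1$ on $[y_0-1,y_0+1]$ and supported within distance $N$ of $y_0$. Then $\|\zeta w\|\le C\|P_{y_0}(\zeta w)\|$. At distance at least $2N$ from $y_0$ we estimate $P_{y_0}(\zeta w)$ by \eqref{a}. At the other points we use \eqref{c} and then \eqref{b}. Taking the supremum over $y_0$, we get
\[
\|w\|\le C\|\mathcal Lw\|+C\big(N^{-\gamma/2}+o(1)\big)\|w\|\,,
\]
with $C$ independent of $N$. We choose $N$ large and then $T$ small to obtain $\|w\|\le C\|\mathcal Lw\|$.

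\textbf{Step 3: Surjectivity.} Take points $y_j\in\T_T$ with spacing between $N/2$ and $N$. Take cutoffs $\zeta_j$ as in \eqref{b}, supported within distance $N$ of $y_j$, with $\sum_j\zeta_j^2=1$. For $f\in\mathcal Y$ put
\[
w^j:=P_{y_j}^{-1}(\zeta_jf)\,,\qquad\mathcal Rf:=\sum_j\zeta_jw^j.
\]
Then
\[
\mathcal L\mathcal Rf-f=\sum_j\big(\mathcal L(\zeta_jw^j)-\zeta_jP_{y_j}w^j\big)\,.
\]
Fix $y$. The sum of the functions $\zeta_jw^j$ with $|y_j-y|>2N$ has norm at most $C\|f\|$ and vanishes within distance $N$ of $y$, so \eqref{a} applies to it. The number of remaining indices is bounded, and for each of them we use \eqref{c} and \eqref{b}. Hence
\[
\|\mathcal L\mathcal R-I\|\le C\big(N^{-\gamma/2}+o(1)\big)\le1/2
\]
for $N$ large and $T$ small. Therefore $\mathcal L$ is surjective.
\end{proof}

We can now prove the result announced in the Introduction.

\begin{theorem}\label{main}
Under the assumptions {\rm(H1)--(H4)}, there exists $T>0$ with the following properties.
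\begin{itemize}
\item[(i)] There is an admissible evolution $X\in C^{1,\alpha}([0,T]\times\T;\Omega)$ whose stress intensity factors belong to $C^{0,\alpha}([0,T]\times\T)$ and satisfy
\[
V=\psi(G)\,,\qquad\Kb=0\,,\qquad|\Kc|<\rho_*\Ka\qquad\text{on }\Lambda_t\text{ for every }t\in[0,T]\,.
\]
\item[(ii)] If $\tilde X$ is an admissible evolution on $[0,\tilde T]$, of class $C^{1,\alpha'}$ for some $\alpha'>0$, which solves \eqref{law}, then $\tilde\Gamma_t=\Gamma_t$ for every $t\le\min\{T,\tilde T\}$.
\end{itemize}
\end{theorem}

\begin{proof}
\textbf{Step 1: Existence.} By \eqref{F} and Theorem \ref{inverse}, there exists $r_0>0$ such that, for all small $T$, the map
\[
w\mapsto w-\mathcal L^{-1}\mathcal F(w)
\]
is a contraction of the ball $\{\|w\|_{\mathcal X}\le r_0\}$ into itself. Its fixed point is the only zero of $\mathcal F$ in this ball. Returning to the original variables, \eqref{ansatz} gives a solution of \eqref{law} on $[0,T]$, and its factors are H\"older continuous by Theorem \ref{bounds}. After reducing $T$, conditions (H3) and (H4) hold on every front $\Lambda_t$. This proves (i).

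\textbf{Step 2: Uniqueness for small times.} Decreasing the exponents, we may assume that $\alpha'=\alpha$. We reparametrize $\tilde X$ so that $\tilde X(0,\cdot)=X^0(0,\cdot)$, and we work in the original variables. Since $\tilde m$, $\tau$, $\tilde n$ are linearly independent, the implicit function theorem gives, for small $t$, functions $\tilde y$ and $w$ of class $C^{1,\alpha}$ such that
\[
\tilde X(t,\tilde y(t,y))=X^0(t,y)+w_1\tilde m+w_2\tilde n\,,\qquad\tilde y(0,y)=y\,,\qquad w(0,y)=0\,.
\]
Equations \eqref{law} are invariant under this change of parameter.

At $t=0$ the velocities of both evolutions are tangent to $\Gamma_0$ and have the same component $\psi(G)$ along $m$. Hence $\partial_tw_1\,\tilde m+\partial_tw_2\,\tilde n$ is a multiple of $\tau$, and so $\partial_tw(0,\cdot)=0$. It follows that $w$, extended by zero and rescaled to the interval $[0,T']$, belongs to $\mathcal X$ and has norm $O((T')^\alpha)$. For $T'$ small it is therefore the zero of $\mathcal F$ found in Step 1. The same argument applies to $X$, so the two families of cracks agree on $[0,T']$.

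\textbf{Step 3: Conclusion.} Let $[0,t_1]$ be the largest interval on which the two families agree. The crack $\Gamma_{t_1}$, with the load $g(t_1+\cdot)$, satisfies (H1)--(H4). If $t_1<\min\{T,\tilde T\}$, Step 2 applied at time $t_1$ contradicts the maximality of $t_1$. This proves (ii).
\end{proof}

\begin{remark}
The condition $\Kb=0$ in (H3) is necessary for an admissible solution to exist, since the factors are continuous in time, and it is preserved by the evolution. It holds, with $\Kc=0$, for a plane crack with an arbitrary $C^{1,\alpha}$ front if the body and the load at $t=0$ are symmetric about the plane of the crack. The later loads need not be symmetric, and the crack is then free to leave its plane.
\end{remark}

\end{document}
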